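\documentclass[11pt,reqno]{amsart}
\usepackage[letterpaper,textwidth=6.18in,textheight=8.8in,centering]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amssymb,lmodern,microtype}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\Oa}{\mathcal O}\newcommand{\R}{\mathbb R}\newcommand{\Q}{\mathbb Q}\newcommand{\Z}{\mathbb Z}
\newcommand{\oo}{\mathfrak o}\newcommand{\fa}{\mathfrak a}\newcommand{\fu}{\mathfrak u}\newcommand{\fw}{\mathfrak w}\newcommand{\fg}{\mathfrak g}
\newcommand{\Ent}{\mathbb H}\newcommand{\pp}{\mathsf p}
\newcommand{\cL}{\mathcal L}\newcommand{\cY}{\mathcal Y}\newcommand{\cI}{\mathcal I}\newcommand{\cX}{\mathcal X}\newcommand{\cP}{\mathcal P}\newcommand{\cT}{\mathcal T}
\newcommand{\dev}[1]{[\![#1]\!]}
\DeclareMathOperator{\vol}{vol}\DeclareMathOperator{\covol}{covol}\DeclareMathOperator{\GL}{GL}\DeclareMathOperator{\SL}{SL}\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\End}{End}\DeclareMathOperator{\Ad}{Ad}\DeclareMathOperator{\Kr}{Kr}\DeclareMathOperator{\Pol}{Pol}\DeclareMathOperator{\Lip}{Lip}
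\newcommand{\stage}[1]{\par\smallskip\noindent\emph{#1.}\enspace}
\begin{document}
\title[A uniform power saving for integral matrices]{A uniform power saving for integral matrices with prescribed characteristic polynomial}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
Let $f$ be a monic polynomial of degree $n$ over the integers of a number field of degree $q$. We show that the number of integral matrices with characteristic polynomial $f$ and norm at most $T$ is $T^{qn(n-1)/2}$ times a polynomial in $\log T$, with a power-saving error. The factorization of $f$ is arbitrary, and the saving is uniform as long as the roots of $f$ are at most $T^{1-\varepsilon}$. We also prove the uniform upper bound conjectured by Habegger, Ostafe and Shparlinski. The dynamical input is a polynomial rate of equidistribution for expanding orbits of the centralizer of a regular nilpotent matrix.
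\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
How accurately can one count the nilpotent integral $n\times n$ matrices in a box of side $T$? Luo, Song and Zeng \cite{LSZ} showed that their number is asymptotic to a constant times $T^{n(n-1)/2}(\log T)^{n-1}$, and they found the leading term for every fixed characteristic polynomial. Their proof uses Ratner's theorem and gives no rate. We show that this term is followed by the lower powers of $\log T$, and that what remains is smaller by a power of $T$. The characteristic polynomial may even vary with $T$, almost up to the point where the box contains no such matrix.

\subsection{The counting problem}
Let $K$ be a number field of degree $q$, with integers $\Oa$, and put $K_\infty=K\otimes_\Q\R$, $D_m=\binom m2$ and $D=D_n$. Fix any norm $\|\cdot\|_0$ on the real vector space $M_n(K_\infty)$. For monic $f\in\Oa[t]$ of degree $n$ set
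\[
 N_f(T)=\#\{X\in M_n(\Oa):\chi_X=f,\ \|X\|_0\le T\}.
\]
Write $f=\prod_{i=1}^kp_i^{e_i}$ with distinct monic irreducibles $p_i$ of degrees $d_i$, and let $\ell=\sum_ie_i$. We measure $f$ by its roots:
\[
 |f|=\max\big(\{1\}\cup\{|\alpha|:\alpha\text{ is a complex root of a conjugate of }f\}\big).
\]
Eigenvalues are bounded by the norm, so $N_f(T)=0$ unless $T\gg|f|$.

For the entry box, where $\|X\|_0$ is the largest modulus of an entry at an infinite place, \cite[Theorem 1.2]{LSZ} states that for fixed $f$
\begin{equation}\label{LSZ}
 N_f(T)\sim C^\Box_{K,f}\,T^{qD}(\log T)^{\ell-1},
\end{equation}
with an explicit constant $C^\Box_{K,f}>0$.

\subsection{The full expansion and the uniform bound}
In the next three theorems $\delta>0$ and $C$ depend only on $K$ and $n$.

\begin{thm}[Counting with a uniform power saving]\label{main}
For every monic $f\in\Oa[t]$ of degree $n$ there is a real polynomial $P_f$ of degree $\ell-1$ such that, for all $T\ge2|f|$,
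\[
 N_f(T)=T^{qD}\Big\{P_f(\log T)+O\Big(\big(|f|/T\big)^{\delta}(\log T)^C\Big)\Big\}.
\]
The implied constant depends only on $K$, $n$ and the norm.
\end{thm}

For the entry box, \eqref{LSZ} identifies the leading coefficient of $P_f$. We deduce Theorem~\ref{main} from a weighted count, in which no symmetry of the weight is required. A \emph{lattice} will always be a discrete cocompact $\Oa$-submodule of $K_\infty^n$.

\begin{thm}[Weighted counting]\label{weighted}
Let $L$ be a lattice, and let $B$ be a $1$-Lipschitz function on $M_n(K_\infty)$ supported in the unit ball of the operator norm. For every monic $f\in\Oa[t]$ of degree $n$ there is a polynomial $P$ of degree at most $\ell-1$ such that, for all $T\ge2|f|$,
\[
 \sum_{\substack{X\in\End_\Oa(L)\\ \chi_X=f}}B(X/T)
 =T^{qD}\Big\{P(\log T)+O_{K,n,L}\Big(\big(|f|/T\big)^{\delta}(\log T)^C\Big)\Big\}.
\]
\end{thm}

\begin{thm}[The uniform upper bound]\label{upper}
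For all monic $f\in\Oa[t]$ of degree $n$ and all $T\ge2$,
\[
 N_f(T)\ll T^{qD}(\log T)^C .
\]
The noncyclic matrices contribute $O(T^{q(D-1)}(\log T)^C)$. The implied constants depend only on $K$, $n$ and the norm.
\end{thm}

For $K=\Q$ this proves the conjecture of Habegger, Ostafe and Shparlinski \cite{HOS} that $N_f(T)\le T^{n(n-1)/2+o(1)}$ uniformly in $f$.

\subsection{Irreducible polynomials of growing height}
\begin{cor}\label{irred}
Take $K=\Q$, the entry box, and $0<\varepsilon\le1$. For irreducible $f$ let $A_f$ be the residue at $s=1$ of the ideal zeta function of $\Z[t]/f$. There is $c_n>0$ such that
\[
 N_f(T)=c_nA_fT^{D}\big(1+O_{n,\varepsilon}(T^{-\delta\varepsilon/4})\big)
 \qquad\text{whenever }T\ge2|f|^{1+\varepsilon}.
\]
\end{cor}
\begin{proof}
Here $P_f$ is constant, and it equals $c_nA_f$ by \cite[Corollary 1.4]{LSZ}. Keeping only the ideals prime to $\operatorname{disc}f$, and applying the Brauer--Siegel theorem in degree $n$, gives $A_f\gg_{n,\epsilon}|f|^{-\epsilon}$ for each $\epsilon>0$. Finally $|f|/T\le T^{-\varepsilon/2}$.
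\end{proof}

The exponent $1+\varepsilon$ cannot be replaced by any number below $1$. We do not reach the endpoint $T\asymp|f|$, which is Linnik's problem on packets of torus orbits; see \cite{ELMV,OAI}. The value of $\delta$ given by the proof is very small, and we do not evaluate the lower coefficients of $P_f$.

\subsection{Earlier results and strategy of proof}
The leading term is due to Eskin, Mozes and Shah \cite{EMS} for irreducible $f$ over $\Q$, to Shapira and Zheng \cite{SZ} for distinct rational roots, to Zhang \cite{Zhang} for squarefree $f$, and to \cite{LSZ} in general. Power savings for $n=2$ go back to spectral methods; see \cite{DRS,KK}. Sarkar \cite{Sarkar} obtained one for a fixed totally real irreducible cubic, from effective equidistribution in rank two \cite{LMWY}. We know of no earlier power saving for $n\ge4$. The uniform upper bounds of \cite{HOS} were improved by Browning, Gundlach and Sawin \cite{BGS}, and Habegger \cite{Hab} reached the conjectured exponent for $n=3$.

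As in \cite{EMS,LSZ}, we average over the ambient lattice and then localize. Section~\ref{marks} marks a cyclic vector, which turns the average into a sum over ideals of $\Oa[t]/f$. This is Hecke's unfolding; compare \cite{ELMV}, and \cite{Yun} for its local form. A bound for these ideals that is independent of $f$, together with integration over shears as in \cite[Section 3]{LSZ}, gives Theorem~\ref{upper} in Section~\ref{uppersec}.

Section~\ref{equisec} proves effective equidistribution for the centralizer of a regular nilpotent, the group that also governs \cite{Sarkar,LSZ}. We borrow from B\'enard and He \cite{BH1,BH2} and Lin \cite{Lin} the use of Brascamp--Lieb inequalities and submodularity to show that dimension is not lost. The new point is that this centralizer contains every highest weight vector of the principal $\mathfrak{sl}_2$, so that an estimate without loss already gives full dimension. No closing lemma or discretized projection theorem is needed. The passage from full dimension to equidistribution follows \cite{Ven,LMWY}.

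Section~\ref{covolsec} treats the matrices whose invariant sublattices all have large covolume. Their mass is a superposition of volumes of perturbations of the chamber in \cite{LSZ}, and is polynomial in $\log T$. In Section~\ref{fixedsec} the remaining matrices are counted by induction on $n$. This division is modeled on Arthur's truncation \cite{Arthur}. From \cite{LSZ} we use as a result only the value and positivity of the leading coefficient.

\section{Marked vectors and orbital measures}\label{marks}
\subsection{Conventions}
The letters $c$ and $C$ denote small and large positive constants which may change from line to line. No constant depends on $f$. We write $A\lesssim B$ for $A\ll(\log T)^CB$, and we always assume $T\ge\max(2,|f|)$.

Give $V=K_\infty^n$ its Euclidean norm, and matrices the operator norm. For $g\in\GL_n(K_\infty)$, $|\det g|$ is the real Jacobian. The space $\cL_n$ of all lattices is a finite union of $\GL_n(K_\infty)$-orbits, and $dL$ is the measure on it that is locally Haar measure.

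Fix representatives of these orbits. A lattice is \emph{$A$-bounded} if it is the image of a representative under some $\gamma$ with $\|\gamma^{\pm1}\|\le A$. For $A\ge2$,
\begin{equation}\label{reduction}
 \min_{0\ne\xi\in L}\|\xi\|\ge A^{-1}\ \text{ and }\ \covol L\le A
 \quad\Longrightarrow\quad L\text{ is $A^C$-bounded}.
\end{equation}
Indeed, by Minkowski's second theorem, successively shortest $K$-independent vectors have length at most $A^C$ and generate a submodule of bounded index. A lattice is \emph{moderate} if it is $T^C$-bounded. Estimates for moderate lattices may depend on this exponent.

We identify $V$ with the polynomials of degree less than $n$, in the basis $t^{n-1},\dots,t,1$. The companion matrix $C_f$ is multiplication by $t$ modulo $f$. It is self-adjoint for the form
\begin{equation}\label{form}
 \langle\xi,\xi'\rangle_f=\text{the coefficient of $t^{n-1}$ in }(\xi\xi'\bmod f).
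\end{equation}
The Gram matrix has determinant $\pm1$, and its entries are integral polynomials in the coefficients of $f$. Put
\[
 f_T(t)=T^{-n}f(Tt),\qquad C_T=C_{f_T},\qquad J=C_{t^n},\qquad (b_T\xi)(t)=\xi(Tt).
\]
Then $b_TC_fb_T^{-1}=TC_T$, $|\det b_T|=T^{qD}$, and $C_T=J+O(|f|/T)$.

\subsection{Ideals containing a monic polynomial}
Let $\oo$ be the completion of $\Oa$ at a finite place $v$, with uniformizer $\varpi$ and residue field $\mathbb F$ of order $\pp$.

\begin{lem}[A bound independent of $f$]\label{ideals}
For monic $f\in\oo[t]$ of degree $n$ and $h\ge1$, the number of ideals of index $\pp^h$ in $\oo[t]/f$ is $O_n\big((h+1)^{2^n}\pp^{\,h-\lceil h/n^2\rceil}\big)$.
\end{lem}
\begin{proof}
\stage{Forgetting $f$}
Let $\mathcal A$ be the set of ideals $\fa\subset\oo[t]$ of index $\pp^h$ whose image in $\mathbb F[t]$ has a generator of degree at most $n$. Put $\fa_j=(\fa:\varpi^j)$, and let $g_j$ be the monic generator of the image of $\fa_j$ in $\mathbb F[t]$. Then
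\[
 g_{j+1}\mid g_j,\qquad[\fa_{j+1}:\fa_j]=\pp^{\deg g_j},\qquad\sum_j\deg g_j=h .
\]
The ideal $\fa_j$ is generated by $\varpi\fa_{j+1}$ and a lift of $g_j$ lying in $\fa_{j+1}$. Two such lifts differ by an element of $\varpi\fa_{j+2}$. So $\fa_{j+1}$ and $g_j$ leave at most $\pp^{\deg g_{j+1}}$ choices for $\fa_j$, and each sequence $(g_j)$ comes from at most $\pp^{h-\deg g_0}$ ideals. There are $\pp^m$ choices of $g_0$ of degree $m$, and each has at most $2^n$ monic divisors. Hence $|\mathcal A|\le(n+1)(h+1)^{2^n}\pp^h$.

\stage{Translating $f$}
The substitutions $t\mapsto t+a$, $a\in\oo$, permute $\mathcal A$. The required number is therefore $\sum_{\fa\in\mathcal A}\vol\{a\in\oo:f(t+a)\in\fa\}$, where $\vol\oo=1$. The $\oo$-module $\oo[t]/\fa$ has $n$ generators, so its exponent $\varpi^\mu$ satisfies $\mu\ge h/n$. The element $1$ has exactly this order and thus generates a direct summand. Projecting $f(t+a)\in\fa$ to that summand gives a monic congruence of degree $n$ for $a$ modulo $\varpi^\mu$. Each solution is within $\pp^{-\mu/n}$ of one of $n$ points of $\overline K_v$. The solutions therefore have volume at most $n\pp^{-\lceil\mu/n\rceil}$.
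\end{proof}

Let $\cI_f$ be the set of $C_f$-stable lattices $I\supset\Oa^n$, and put $N(I)=[I:\Oa^n]$. It is the restricted product of the analogous local sets $\cI_{f,v}$. Duality for \eqref{form} matches these lattices with ideals of the same index. Lemma~\ref{ideals} gives
\begin{equation}\label{localsums}
 \sum_{I\in\cI_{f,v}}N(I)^{-1}=1+O(\pp^{-1}),\qquad
 \sum_{I\in\cI_{f,v}}N(I)^{-1+1/(2n^2)}\ll1 .
\end{equation}
Multiplying the first estimate over $\pp\le T^C$, we obtain
\begin{equation}\label{globalsum}
 \sum_{I\in\cI_f,\ N(I)\le T^C}N(I)^{-1}\lesssim1 .
\end{equation}

\subsection{Orbital measures}
Let $v$ be any place, and let $f\in K_v[t]$ be monic of degree $n$. The Krylov matrix
\[
 \Kr(X,\xi)=(X^{n-1}\xi,\dots,X\xi,\xi)
\]
identifies $\GL_n(K_v)$ with the set of pairs consisting of a cyclic $X$ with $\chi_X=f$ and a cyclic vector $\xi$. The inverse map is $g\mapsto(gC_fg^{-1},g1)$. The centralizer of $C_f$ acts simply transitively on cyclic vectors, and has Haar measure $d^\times z=d(z1)/|\det z|_v$, with the normalized absolute value. Let $\eta_f=dg/d^\times z$ be the invariant measure on the orbit of $C_f$. Equivalently,
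\begin{equation}\label{krylov}
 d\eta_f(X)\,d\xi=|\det g|_v\,dg\qquad(g=\Kr(X,\xi)).
\end{equation}
At a finite place give $\GL_n(\oo)$ and $\oo^n$ mass one. For integral $f$, decomposing \eqref{krylov} into cosets of $\GL_n(\oo)$ gives
\begin{equation}\label{localmark}
 \sum_{I\in\cI_{f,v}}\frac{\Phi(I)}{N(I)}
 =\int_{M_n(\oo)}\int_{\oo^n}\Phi\big(\Kr(X,\xi)^{-1}\oo^n\big)\,d\xi\,d\eta_f(X).
\end{equation}
We need Harish-Chandra's descent formula without a coprimality assumption.

\begin{lem}[Descent]\label{descent}
If $f=f_1f_2$ with monic factors, then
\[
 \eta_f(\phi)=c\int\phi\left(\kappa\begin{pmatrix}X_1&Z\\0&X_2\end{pmatrix}\kappa^{-1}\right)
 dZ\,d\eta_{f_1}(X_1)\,d\eta_{f_2}(X_2)\,d\kappa .
\]
Here $\kappa$ runs over the standard maximal compact subgroup, and $c$ depends only on $v$ and the degrees.
\end{lem}
\begin{proof}
First let $f$ be squarefree. In the coordinates $g=\kappa\left(\begin{smallmatrix}1&s\\0&1\end{smallmatrix}\right)\operatorname{diag}(g_1,g_2)$, Haar measure is $c\,d\kappa\,ds\,dg_1\,dg_2$. The Chinese remainder map gives $d^\times z_1\,d^\times z_2=|\operatorname{Res}(f_1,f_2)|_v\,d^\times z$. The substitution $Z=sX_2-X_1s$ gives $dZ=|\operatorname{Res}(f_1,f_2)|_v\,ds$. The formula follows.

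In general both sides are carried by cyclic matrices, because for cyclic $X_1,X_2$ the block matrix is cyclic for a nonempty Zariski open set of $Z$. If $\phi$ is continuous with compact support in the cyclic locus, then $X_1$ and $X_2$ also range over compact sets of cyclic matrices. By \eqref{krylov} both sides are then continuous in $(f_1,f_2)$.
\end{proof}

Return to $f\in\Oa[t]$, and let $\eta_T$ be the product over the infinite places of the measures $\eta_{f_T}$. For $Y\in M_n(K_\infty)$ put, with the ordinary modulus,
\[
 \Delta(Y,\xi)=\min_{v\mid\infty}|\det\Kr(Y_v,\xi_v)|,\qquad \Delta(Y)=\max_{\|\xi\|\le1}\Delta(Y,\xi).
\]
The function $\Delta(Y)$ is Lipschitz on bounded sets and vanishes on noncyclic matrices. Conjugation by a bounded element changes it by a bounded factor.

\begin{lem}[The singular set]\label{singular}
A fixed ball has $\eta_T$-measure $O(1)$. If $n\ge2$, the part of it where $\Delta\le u$ has measure $O((u+|f|/T)^{1/D})$.
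\end{lem}
\begin{proof}
Apply Lemma~\ref{descent} until all the factors of $f_T$ are irreducible over $K_v$. A linear factor gives a point mass at a number of size $O(|f|/T)$. A real factor $(t-\alpha)^2+\beta^2$ gives the matrices
\[
 \alpha+\begin{pmatrix}x&y+z\\y-z&-x\end{pmatrix},\qquad z^2=x^2+y^2+\beta^2,
\]
with invariant measure $c\,dx\,dy/|z|$. Translation and scaling in \eqref{krylov} show that $c$ is independent of $\alpha,\beta$. Putting $\alpha=\beta=0$ increases the density and moves each matrix by $O(|f|/T)$.

Thus $\eta_T(\Omega)$ is at most a constant times the $\eta_{t^n}$-measure of the $O(|f|/T)$-neighborhood of $\Omega$. By Lemma~\ref{descent}, $\eta_{t^n}$ is the compact average of Lebesgue measure on the strictly upper triangular matrices $U$. Finally $\Delta(U)\gg\min_v\prod_{j<n}|(U_v)_{j,j+1}|^{j}$, so $\Delta(U)\le u$ forces one of these entries to be $O(u^{1/D})$.
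\end{proof}

\subsection{Unfolding the marked vector}
Let $\cY_T$ be the set of lattices stable under $TC_T$. It is a countable union of orbits of the centralizer of $C_T$, with discrete stabilizers. Give it the measure $\nu_T$ which is locally $T^{-qD}d^\times z$. Conjugation by $b_R$ multiplies $d^\times z$ by $R^{qD}$, so $b_R$ carries $(\cY_{T/R},\nu_{T/R})$ to $(\cY_T,\nu_T)$. Since $dg=d\eta_T\,d^\times z$, unfolding gives
\begin{equation}\label{unfold}
 \int_{\cL_n}\sum_{\substack{X\in\End L\ \mathrm{cyclic}\\\chi_X=f}}\Phi(L,X/T)\,dL
 =T^{qD}\iint\Phi(gM,Y)\,d\nu_T(M)\,d\eta_T(Y),
\end{equation}
where $g$ is any solution of $Y=gC_Tg^{-1}$.

Let $z_\xi=\Kr(C_T,\xi)$, which is multiplication by $\xi$ modulo $f_T$. A cyclic vector $\xi$ belongs to $M\in\cY_T$ exactly when $M=z_\xi b_TI$ with $I\in\cI_f$. In that case $\covol M=c_0T^{qD}|\det z_\xi|/N(I)$, where $c_0=\covol\Oa^n$. Hence
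\begin{equation}\label{mark}
 \int\covol(M)\sum_{\xi\in M\ \mathrm{cyclic}}\Phi(M,\xi)\,d\nu_T(M)
 =c_0\sum_{I\in\cI_f}\frac1{N(I)}\int_V\Phi(z_\xi b_TI,\xi)\,d\xi .
\end{equation}
If $\|\xi\|\le T^C$ and $\covol M\ge T^{-C}$ on the support of $\Phi$, then $N(I)$ is at most a power of $T$, and \eqref{globalsum} applies.

Long marks recover $\nu_T$ itself. Let $T$ be large, let $\Omega$ be a ball of radius $\asymp1/T$ about $1\in V$, and let $\lambda=T^{C_1}$ with $C_1$ sufficiently large. A moderate $M$ has $(1+O(1/T))\vol(\lambda\Omega)/\covol M$ points in $\lambda\Omega$, and they are all cyclic. For $\Phi\ge0$ supported on moderate lattices, \eqref{mark} therefore gives
\begin{equation}\label{longmark}
 \nu_T(\Phi)=\big(c_0+O(1/T)\big)\sum_{N(I)\le T^C}\frac1{N(I)\vol\Omega}\int_\Omega\Phi(\lambda z_\xi b_TI)\,d\xi .
\end{equation}
In particular, the moderate lattices have $\nu_T$-measure $\lesssim1$.

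\section{The uniform upper bound}\label{uppersec}
Let $\cL_n(C_0)$ consist of the lattices of covolume at least $T^{-C_0}$ whose vectors of length at most $1$ span $V$ over $\R$.

\begin{prop}[The bound on average]\label{avgupper}
For fixed $C_0$,
\[
 \int_{\cL_n(C_0)}\#\{X\in\End L:\chi_X=f,\ \|X\|\le T\}\,dL\lesssim T^{qD}.
\]
The noncyclic $X$ contribute $\lesssim T^{q(D-1)}$. For $n\ge2$, those with $\Delta(X/T)\le u$ contribute $\lesssim T^{qD}(u+|f|/T)^{1/D}$.
\end{prop}
\begin{proof}
\stage{Marking a generic vector}
Let $f_1$ be the minimal polynomial of $X$, of degree $m$. It has at most $2^n$ possible values, and we fix it. The vectors $\xi$ with $\dim K[X]\xi<m$ lie in at most $n$ proper subspaces. A lattice in $\cL_n(C_0)$ has bounded covering radius, so a fixed large ball contains $\gg1/\covol L$ of its points. Take $qn$ independent vectors of length at most $1$. Adding a combination of them with coefficients in $\{0,\dots,n\}$ moves any given point off the exceptional subspaces. It therefore suffices to bound
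\begin{equation}\label{pairs}
 \int_{\cL_n(C_0)}\covol(L)\,\#\{(X,\xi):\xi\in L,\ \|\xi\|\le C,\ \dim K[X]\xi=m\}\,dL .
\end{equation}

\stage{Cyclic matrices}
Let $m=n$, and restrict $X/T$ to a subset $\Omega$ of the unit ball. Apply \eqref{unfold} and \eqref{mark}, and substitute $g\xi$ for $\xi$. The lattice becomes $\Kr(Y,\xi)b_TI$, with $\Kr(Y,\xi)$ bounded, so $N(I)\le T^C$. By \eqref{globalsum}, the integral \eqref{pairs} is $\lesssim T^{qD}\eta_T(\Omega)$, and Lemma~\ref{singular} applies. Of the conditions defining $\cL_n(C_0)$, this bound for \eqref{pairs} uses only the one on the covolume.

\stage{Noncyclic matrices}
Let $m<n$, and argue by induction on $n$. Put $L_1=L\cap K[X]\xi$ and $L_2=L/L_1$, with covolumes $h_1,h_2$. We have $h_2\le1$ and $h_1\ll T^{qD}$. Thus $h_1\ge T^{-C_0}$ and $L_2\in\cL_{n-m}(C)$. Unfold the sum over $L_1$ in the coordinates
\[
 L=\kappa\begin{pmatrix}1&s\\0&1\end{pmatrix}(L_1\oplus L_2),\qquad
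 \kappa^{-1}X\kappa=\begin{pmatrix}X_1&Z+sX_2-X_1s\\0&X_2\end{pmatrix}.
\]
Here $Z\in\Lambda=\Hom_\Oa(L_2,L_1)$ and $s\in\Lambda_\R/\Lambda$. The measure is a constant times $d\kappa\,ds\,dL_1\,dL_2$, where $ds$ is Lebesgue measure.

Let $\mathcal S\subset\Lambda_\R$ be the image of $s\mapsto sX_2-X_1s$. The ring $K[t]/f_1$ is self-injective, so $K[X]\xi$ has an invariant complement. This says that $Z\in\mathcal S$. The induced map of tori $\Lambda_\R/\Lambda\to\mathcal S/(\mathcal S\cap\Lambda)$ is onto, and hence
\[
 \int\#\{Z\in\mathcal S\cap\Lambda:\|Z+sX_2-X_1s\|\le T\}\,ds
 \ll T^{\dim_\R\mathcal S}\,\frac{\covol\Lambda}{\covol(\mathcal S\cap\Lambda)} .
\]
The last ratio is the covolume of the image of $\Lambda$ in $\Lambda_\R/\mathcal S$. Since $\xi$ is cyclic for $X_1$ and $f_1(X_2)=0$, the map $\alpha\mapsto\xi\otimes\alpha$ is an isomorphism from the dual of $K_\infty^{n-m}$ onto $\Lambda_\R/\mathcal S$. It has bounded norm and sends $\Hom_\Oa(L_2,\Oa)$ into the image of $\Lambda$. So the ratio is $O(1/h_2)$, and $\dim_\R\mathcal S=q(m-1)(n-m)$.

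The weight $\covol L=h_1h_2$ in \eqref{pairs} has now become $h_1$. Apply the cyclic case to $(L_1,X_1,\xi)$ and the induction hypothesis to $(L_2,X_2)$. The total is
\[
 \lesssim T^{q(D_m+(m-1)(n-m)+D_{n-m})}=T^{q(D-(n-m))}.
\]
As $T^{-q}\le(|f|/T)^{1/D}$, all the assertions follow.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{upper}]
Fix a lattice $L$. A suitable scalar multiple of it has a compact neighborhood contained in $\cL_n(C_0)$ for all $T\ge2$, if $C_0$ is large. Conjugating within this neighborhood changes $\|X\|$ and $\Delta$ by bounded factors. So all three bounds of Proposition~\ref{avgupper} hold for the single lattice $L$. There is no $X$ with $\|X\|\le T$ when $|f|>T$, and all norms are comparable.
\end{proof}

\section{Equidistribution of the centralizer of a regular nilpotent}\label{equisec}
Let $n\ge2$ and $G=\SL_n(K_\infty)$, with Lie algebra $\fg$ and a right-invariant Riemannian metric. The space $\cL_n/K_\infty^\times$ is a finite union of $G$-orbits. Let $\cX$ be one of them, with invariant probability $\mu$. A point of $\cX$ is $A$-bounded if some lattice representing it is. Put
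\[
 \fu=\bigoplus_{j=1}^{n-1}K_\infty J^j,\qquad a_R=R^{-(n-1)/2}b_R,\qquad
 \cP_R\phi(x)=\frac1{\vol\fu(1)}\int_{\fu(1)}\phi(a_Re^wx)\,dw,
\]
where $\fu(r)$ is the ball of radius $r$. The algebra $\fu$ is abelian, and $\Ad(a_R)J^j=R^jJ^j$. Write $\|\phi\|_{\Lip}$ for the sum of the supremum norm and the Lipschitz constant.

\begin{thm}[A polynomial rate]\label{equi}
There is $c>0$ such that, for $R\ge2$ and every $R^c$-bounded $x\in\cX$,
\[
 |\cP_R\phi(x)-\mu(\phi)|\ll R^{-c}\|\phi\|_{\Lip}.
\]
\end{thm}

\subsection{Separated sets in a representation of \texorpdfstring{$\SL_2$}{SL2}}
Let $\Pol_d$ be the real polynomials of degree less than $d$, with the coefficients as coordinates. Let
\[
 \alpha_SP(z)=S^{(d-1)/2}P(z/S),\qquad\upsilon_sP(z)=P(z+s).
\]
Fix a finite direct sum $\mathcal W=\bigoplus_j\Pol_{d(j)}$, and put $m=\max_jd(j)^3$. In this subsection implied constants depend only on $\mathcal W$.

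For a bounded random vector $X$, let $\Ent(X)$ be the Shannon entropy of the unit cube containing $X$. Conditioning on a vector means conditioning on its cube. For a linear map $\pi$ we have $\Ent(\pi X\mid X)\ll\log(2+\|\pi\|)$.

Given $b\ge2$, put $g_s=\alpha_b\upsilon_s$. For $0<y<1$, let $\beta_y$ act on each summand $\Pol_d$ by the scalar $b^{(d-1)/2-\lfloor yd\rfloor}$. It commutes with $g_s$, and each exponent has mean zero in $y$.

\begin{lem}[One step]\label{onestep}
Uniformly in $b$ and in the random vector $X\in\mathcal W$,
\[
 \frac1m\sum_{s=1}^m\Ent(g_sX)\ge\int_0^1\Ent(\beta_yX)\,dy-O(1).
\]
\end{lem}
\begin{proof}
\stage{Jets}
For $1\le k\le d$, let $\pi_{k,s}:\Pol_d\to\R^k$ give the first $k$ Taylor coefficients at $s$. We claim that for every bounded random $Z\in\Pol_d$,
\begin{equation}\label{BL}
 \frac1m\sum_{s=1}^m\Ent(\pi_{k,s}Z)\ge\frac kd\,\Ent(Z)-O(1).
\end{equation}
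This is clear for $k=d$. Let $k<d$ and $p=d/(km)$. By the finiteness criterion of \cite{BCCT}, the Brascamp--Lieb inequality
\[
 \int\prod_s\phi_s(\pi_{k,s}P)^p\,dP\ll\prod_s\Big(\int\phi_s\Big)^p\qquad(\phi_s\ge0)
\]
holds provided that $\dim W\le p\sum_s\dim\pi_{k,s}W$ for every subspace $W$, with equality for $W=\Pol_d$. The equality is clear. If $0<w=\dim W<d$, the Wronskian of $W$ is a nonzero polynomial of degree less than $d^2$. Away from its zeros, $\dim\pi_{k,s}W=\min(w,k)\ge wk/(d-1)$. Since $m\ge d^3$, the criterion is satisfied.

Let $Z'$ be uniform in the cube of $Z$, and take for $\phi_s$ the density of $\pi_{k,s}Z'$. Jensen's inequality gives $h(Z')\le p\sum_sh(\pi_{k,s}Z')+O(1)$ for the differential entropy $h$, as in \cite{CC}. We have $h(Z')=\Ent(Z)$ and $h(\pi_{k,s}Z')\le\Ent(\pi_{k,s}Z)+O(1)$. This proves \eqref{BL}.

\stage{Ordering the scales}
List the pairs $(j,k)$ with $1\le k\le d(j)$ as $(j_i,k_i)$, so that $y_i=k_i/d(j_i)$ is nonincreasing. Let $Z_i$ be the $j_i$th component of $X$ multiplied by $b^{(d(j_i)+1)/2-k_i}$. Each coordinate of $\pi_{k_i,s}Z_i$ is a coordinate of $g_sX$ times a number at most $1$. The chain rule gives
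\[
 \Ent(g_sX)\ge\Ent\big((\pi_{k_i,s}Z_i)_i\big)-O(1)\ge\sum_i\Ent(\pi_{k_i,s}Z_i\mid Z_1,\dots,Z_{i-1})-O(1).
\]
Average over $s$ and apply \eqref{BL} to the conditional laws. Up to $O(1)$, the result is at least
\[
 \sum_iy_i\,\Ent(Z_i\mid Z_1,\dots,Z_{i-1})=\int_0^1\Ent\big((Z_i)_{y_i>y}\big)\,dy .
\]
Every component of $\beta_yX$ occurs among the $Z_i$ with $y_i>y$, namely for $k=\lfloor yd\rfloor+1$.
\end{proof}

\begin{lem}[Separation is nearly preserved]\label{separated}
For $\epsilon>0$ there are $b\ge2$ and $0<\gamma\le\epsilon$ as follows. For every sufficiently large power $S$ of $b$ there is a set $\Sigma\subset[0,2m]$, with $1\le|\Sigma|\le S^\epsilon$, such that if $A\subset\mathcal W$ is finite and $1$-separated and
\[
 \mathcal G\subset A\times\Sigma,\qquad|\mathcal G|\ge S^{-\gamma}|A||\Sigma|,
\]
then $\{\alpha_S\upsilon_\sigma P:(P,\sigma)\in\mathcal G\}$ meets at least $S^{-\epsilon}|A|$ unit cubes.
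\end{lem}
\begin{proof}
Let $b>m$ be an integer and $S=b^h$. Let $\Sigma$ consist of the $m^h$ numbers $\sigma=\sum_{l=1}^hs_lb^{1-l}$ with $s_l\in\{1,\dots,m\}$. Then $\alpha_S\upsilon_\sigma=g_{s_h}\cdots g_{s_1}$. Choose $(X_0,\sigma)$ uniformly from $\mathcal G$, and put $X_l=g_{s_l}X_{l-1}$. Let $\varepsilon_l$ be $\log m$ minus the entropy of $s_l$ given the exact values of $X_0,s_1,\dots,s_{l-1}$. The lower bound for $|\mathcal G|$ and the separation of $A$ give
\[
 \Ent(X_0)\ge\log|A|-\gamma\log S-O(1),\qquad\sum_l\varepsilon_l\le\gamma\log S .
\]

By Pinsker's inequality we can couple $s_l$ to a uniform digit $s_l'$, independent of $X_{l-1}$, with $\mathbb P(s_l\ne s_l')\le\sqrt{\varepsilon_l}$. Conditioning on $s_l$ or $s_l'$ changes an entropy by $O(1)$, and $\|g_{s'}g_s^{-1}\|\le b^{O(1)}$. Thus, for any map $\beta$ which is scalar on each summand,
\[
 \Ent(\beta X_l)\ge\frac1m\sum_s\Ent(g_s\beta X_{l-1})-O(1+\sqrt{\varepsilon_l}\log b).
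\]
Apply this and Lemma~\ref{onestep} for $l=h,\dots,1$. With independent uniform $y_1,\dots,y_h$ we obtain
\[
 \Ent(X_h)\ge\mathbb E\,\Ent(\beta_{y_1}\cdots\beta_{y_h}X_0)-O\Big(h+\log b\sum_l\sqrt{\varepsilon_l}\Big).
\]
On each summand the exponent of $b$ in $\beta_{y_1}\cdots\beta_{y_h}$ is a sum of $h$ independent bounded variables of mean zero. So the expectation is at least $\Ent(X_0)-O(\sqrt h\log b)$. By Cauchy--Schwarz,
\[
 \Ent(X_h)\ge\log|A|-O\Big(\frac1{\log b}+\frac1{\sqrt h}+\gamma+\sqrt{\gamma\log b}\Big)\log S .
\]
Choose $b$ large, then $\gamma$ small, then $h$ large. The number of cubes met by $X_h$ is at least $\exp\Ent(X_h)$.
\end{proof}

\subsection{Thickening without loss of volume}
The matrix $J$ and the group $a_S$ come from a principal $\SL_2(\R)$. Under it $\fg$ is a sum of spaces $\Pol_{2j+1}$ with $1\le j<n$, on which $\Ad a_S=\alpha_S$ and $\Ad e^{sJ}=\upsilon_s$. The constant polynomials make up $\ker\operatorname{ad}J=\fu$. Differentiation therefore identifies $\fg/\fu$ with a sum $\mathcal W$ of spaces $\Pol_{2j}$. Writing a bar for passage to this quotient, we have
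\begin{equation}\label{halfshift}
 S^{1/2}\,\overline{\Ad}(a_S)=\alpha_S,\qquad\overline{\Ad}(e^{sJ})=\upsilon_s .
\end{equation}
The factor $S^{1/2}$ is the source of all the gain. Define the tube
\[
 \cT_r=\{e^z:z\in\fg,\ \|z\|<r^{1/2},\ \|\bar z\|<r\}.
\]

\begin{prop}[Growth of tubes]\label{tubes}
For $\epsilon>0$ there are $b\ge2$ and $\gamma'>0$ as follows. If $S$ is a sufficiently large power of $b$, $0<r\le S^{-4n}$, and $E\subset\cX$ is Borel, then $E'=\{x:\cP_S\mathbf1_E(x)\ge S^{-\gamma'}\}$ satisfies
\[
 \mu(\cT_{rS^{1/2}}E')\le S^\epsilon\mu(\cT_rE).
\]
\end{prop}
\begin{proof}
Take $b,\gamma,\Sigma$ from Lemma~\ref{separated} with $\epsilon/3$ in place of $\epsilon$. Put $\gamma'=\gamma/2$, $\theta=S^{-\gamma'}$, $r'=rS^{1/2}$ and $r_0=rS^n\le r^{1/2}$. Identify the orthogonal complement $\fw$ of $\fu$ with $\mathcal W$. For $x\in\cX$ and $g\in G$ let
\[
 Z(x)=\{v\in\fw(r_0):e^vx\in\cT_{r'}E'\},\qquad
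 Z_g(x)=\{v\in\fw(3r_0):ge^vx\in\cT_rE\}.
\]
With $g(\sigma,w)=a_Se^{\sigma J+w}$, we shall prove that
\begin{equation}\label{localtube}
 \vol Z(x)\ll\theta^{-1}S^{\epsilon/3}\sum_{\sigma\in\Sigma}\int_{\fu(C)}\vol Z_{g(\sigma,w)}(x)\,dw .
\end{equation}
Integrating over $x$ and using the invariance of $\mu$ then gives $\mu(\cT_{r'}E')\ll S^{5\epsilon/6}\mu(\cT_rE)$, which suffices. This is Calder\'on's transference argument, and it needs no bound for the injectivity radius.

\stage{A separated set}
Let $v\in Z(x)$, so that $e^{-z}e^vx\in E'$ for some $z$ with $\|z\|<r'^{1/2}$ and $\|\bar z\|<r'$. Terms of second order in $z$ and $v$ are $O(r')$. Hence $e^{-z}e^v=e^{w_1}e^{v_1}$ with $w_1\in\fu(1)$, $v_1\in\fw(2r_0)$ and $v_1=v+O(r')$. By the definition of $E'$,
\[
 \vol\{w\in\fu(2):a_Se^we^{v_1}x\in E\}\gg\theta .
\]
Let $A$ be a maximal $C'r'$-separated set of these $v_1$, with $C'$ large. Then $\vol Z(x)\ll r'^{\dim\fw}|A|$.

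Translating $w$ by $\sigma J$ shows that each $(v,\sigma)\in A\times\Sigma$ belongs to
\[
 \mathcal G_w=\{(v,\sigma)\in A\times\Sigma:g(\sigma,w)e^vx\in E\}
\]
for a set of $w\in\fu(C)$ of volume $\gg\theta$. So $\mathcal G_w$ has density at least $c\theta\ge S^{-\gamma}$ for a set of $w\in\fu(C)$ of volume $\gg\theta$. For such a $w$, apply Lemma~\ref{separated} to the $1$-separated set $\overline{\Ad}(e^w)A/r'$. By \eqref{halfshift}, the points $\overline{\Ad}(g(\sigma,w))v$ with $(v,\sigma)\in\mathcal G_w$ meet at least $S^{-\epsilon/3}|A|$ cubes of side $r$.

\stage{Returning to the group}
Let $(v,\sigma)\in\mathcal G_w$ and $g=g(\sigma,w)$, so that $\|\Ad g^{\pm1}\|\ll S^{n-1}$. If $v'\in\fw$ and $\|\overline{\Ad}(g)v'\|<r/2$, then $\|v'\|\ll S^{n-1}r$ and
\[
 ge^{v+v'}x=e^z\,ge^vx,\qquad z=\Ad(g)v'+O(S^{n-1}r_0^2).
\]
Since $r\le S^{-4n}$ and $S$ is large, $e^z\in\cT_r$. Thus $v+v'\in Z_g(x)$. The determinant of $\overline{\Ad}(g)$ is $S^{-\dim\fw/2}$, so
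\[
 \sum_\sigma\vol Z_{g(\sigma,w)}(x)\gg r'^{\dim\fw}S^{-\epsilon/3}|A| .
\]
Integration over $w$ proves \eqref{localtube}.
\end{proof}

\subsection{The spectral gap}
The space $\cX$ is the quotient of the center-free group $G/Z(G)$ by an irreducible nonuniform lattice. By \cite[Theorem 1.12 and Corollary 3.5]{KM}, the correlations of smooth functions of mean zero decay like a fixed negative power of $\|g\|$, with a constant controlled by Sobolev norms. After smoothing by convolution this gives $0<\kappa<1$ such that
\begin{equation}\label{mixing}
 \Big|\int\phi(e^{sJ}x)\overline{\phi(x)}\,d\mu(x)\Big|\ll(1+|s|)^{-\kappa}\|\phi\|_{\Lip}^2\qquad\text{if }\mu(\phi)=0 .
\end{equation}

\begin{proof}[Proof of Theorem~\ref{equi}]
Assume $\mu(\phi)=0$ and $\|\phi\|_{\Lip}\le1$. Fix an integer $N$ with
\[
 \frac{N\kappa}{16n+8}>(4n+2)\dim G+1,
\]
and take $\epsilon=1/N$ in Proposition~\ref{tubes}. After absorbing a bounded element $a_{R'}$ into $\phi$, we may assume that $R=S^N$ with $S$ a large power of $b$. We may also assume that $x$ is $S$-bounded.

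\stage{The exceptional set}
Put $S_1=R^{1/(8n+4)}$ and $\tilde\phi(y)=S_1^{-1}\int_0^{S_1}\phi(e^{sJ}y)\,ds$. Since $e^{sJ}a_Re^w=a_Re^{w+sJ/R}$, we have $\cP_R\phi=\cP_R\tilde\phi+O(S_1/R)$. It suffices to bound $\cP_R\mathbf1_{E_0}(x)$ by a negative power of $R$, where $E_0=\{|\tilde\phi|>2S_1^{-\kappa/4}\}$.

Let $r=S^{-4n-N/2}$. The Lipschitz constant of $\tilde\phi$ is $O(S_1^{2n})$, so $|\tilde\phi|>S_1^{-\kappa/4}$ on $\cT_rE_0$. By \eqref{mixing}, $\|\tilde\phi\|_2^2\ll S_1^{-\kappa}$. Hence $\mu(\cT_rE_0)\ll S_1^{-\kappa/2}$.

\stage{Iteration}
Put $E_{i+1}=E_i'$. Applying Proposition~\ref{tubes} $N$ times gives
\[
 \mu(\cT_{S^{-4n}}E_N)\ll S\cdot S_1^{-\kappa/2}.
\]
On the other hand $\mu(\cT_{S^{-4n}}x)\gg S^{-(4n+2)\dim G}$, because $x$ is $S$-bounded. By the choice of $N$ we have $x\notin E_N$, that is, $\cP_S\mathbf1_{E_{N-1}}(x)<S^{-\gamma'}$.

The identity $a_Se^{w'}a_te^w=a_{St}\exp(w+\Ad(a_t^{-1})w')$ shows that $\cP_{St}\mathbf1_E=\cP_t\cP_S\mathbf1_E+O(1/t)$. Therefore
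\[
 \cP_{S^{N-i}}\mathbf1_{E_i}(x)\le S^{-\gamma'}+\cP_{S^{N-i-1}}\mathbf1_{E_{i+1}}(x)+O(1/S)\qquad(0\le i\le N-2).
\]
Summing gives $\cP_R\mathbf1_{E_0}(x)\ll S^{-\gamma'}+S^{-1}$.
\end{proof}

\section{Covolumes of invariant subspaces}\label{covolsec}
In this section $|f|/T$ is smaller than a suitable constant. If $X\in\End L$ is cyclic with $\chi_X=f$, its invariant $K$-subspaces are the kernels $F=\ker f_F(X)$ of the divisors $f_F=\prod p_i^{m_i}$ of $f$. We use the same label $F$ for all such $X$. With $m=\dim F=\deg f_F$, put
\[
 y_F(L,X)=\log\covol(L\cap F)-\frac mn\log\covol L .
\]
This is unchanged when $L$ is multiplied by an element of $K_\infty^\times$. For $M\in\cY_T$, the endomorphism attached to $gM$ is always $TgC_Tg^{-1}$, and we omit it. When $g=1$, the span of $F$ has the $K_\infty$-basis
\begin{equation}\label{position}
 t^j(f/f_F)_T=t^{n-m+j}+O(|f|/T)\qquad(0\le j<m).
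\end{equation}

\subsection{Nondivergence}
\begin{prop}[Little mass in the cusp]\label{nondiv}
Let $2\le A\le T$. The moderate $M\in\cY_T$ that satisfy $y_F(M)\ge0$ for all $F$, and have no $A$-bounded scalar multiple, form a set of $\nu_T$-measure $\lesssim A^{-c}$.
\end{prop}
\begin{proof}
\stage{Passing to a quotient}
Fix $F\ne K^n$. Let $f'=f/f_F$, of degree $n'$, and let $\cY_T',\nu_T'$ be the corresponding objects. Reduction modulo $f'_T$ is a bounded map $\pi$ with a bounded right inverse. It takes moderate lattices in $\cY_T$ to moderate lattices in $\cY_T'$, because $M\cap F\supset f'(TC_T)M$ has covolume at most $T^C$. We claim that
\begin{equation}\label{push}
 \pi_*(\nu_T|_{\rm moderate})\lesssim\nu_T' .
\end{equation}

Write $I'\in\cI_{f'}$ for the reduction of $I\in\cI_f$. At a finite place, insert Lemma~\ref{descent} with $f_2=f'$ into \eqref{localmark}. Then $I'=\Kr(X_2,\xi_2)^{-1}\oo^{n'}$, where $\xi_2$ is the lower part of $\xi$, and the other variables integrate to a constant. Thus the sum of $N(I)^{-1}$ over the fiber of $I'$ is $c_vN(I')^{-1}$. Taking $I'=\oo^{n'}$ shows that $1\le c_v\le1+O(\pp^{-1})$. Globally, the $I$ above $I'$ with $N(I)\le T^C$ therefore have total weight $\lesssim N(I')^{-1}$. Since $\pi(z_\xi b_TI)=z_{\pi\xi}b_TI'$, applying \eqref{longmark} to $f$ and to $f'$ proves \eqref{push}.

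\stage{A short cyclic covector}
Let $M$ be as in the statement. By \eqref{reduction} for the dual lattice, there is a nonzero $\alpha\in\Hom_\Oa(M,\Oa)$ with $\|\alpha\|\ll A^{-c}\covol(M)^{-1/(qn)}$. Let $F$ be the largest invariant subspace in its kernel. There are at most $2^n$ choices for $F$. Let $M'\in\cY_T'$ be the dual of $\pi M$ for the form \eqref{form} attached to $f'_T$. Then $\alpha$ gives a cyclic vector of $M'$. The condition $y_F\ge0$ gives $\covol(\pi M)\ll\covol(M)^{n'/n}$, so this vector has length
\[
 \ll A^{-c}\covol(M')^{1/(qn')}.
\]
Duality preserves $\nu_T'$, since it interchanges the actions of $z$ and $z^{-1}$. By \eqref{mark} and \eqref{globalsum}, the lattices with such a vector and with covolume in a given dyadic range have $\nu_T'$-measure $\lesssim A^{-c}$. There are $O(\log T)$ ranges, and \eqref{push} completes the proof.
\end{proof}

\subsection{The truncated mass is a polynomial}
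From now on $T$ runs over a window $[T_0,4T_0]$, and $\vartheta=|f|/T_0$. For a function $\Phi$ of $T$, define the seminorm
\[
 \dev{\Phi}=\inf_{\deg P\le\ell-1}\ \sup_{T_0\le T\le4T_0}|\Phi(T)-P(\log T)| .
\]
Let $\psi(y)=\min(1,y_+)$, where $y_+=\max(y,0)$. For $H\ge2$, independent of $T$ in the window, put
\[
 \Psi(L,X)=\prod_{0\ne F\ne K^n}\psi\big(y_F(L,X)-\log H\big),\qquad
 \varphi(L)=(1-|\log\covol L|)_+ .
\]
A vector $\xi\in L$ generating $F$ satisfies $\covol(L\cap F)\ll\|\xi\|^{qm}\|X\|^{qD_m}$. So if $\|g^{\pm1}\|\le T$ and $(\varphi\Psi)(gM)\ne0$, then $M$ is moderate by \eqref{reduction}.

\begin{prop}[Polynomial mass]\label{mass}
Let $\cL^\circ$ be a union of connected components of $\cL_n$. If $\|g^{\pm1}\|\le H\le T_0^c$, then
\[
 \mathcal M_g(T)=\int(\mathbf1_{\cL^\circ}\varphi\Psi)(gM)\,d\nu_T(M)
 \quad\text{satisfies}\quad\dev{\mathcal M_g}\lesssim H^C\vartheta+T_0^{-c}.
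\]
\end{prop}
\begin{proof}
Since $\mathcal M_g\lesssim1$, we may assume that $H^C\vartheta$ is small. Put $\tau=\log T$ and $Q(m)=qm(n-m)/2$.

\stage{A sum over $\cI_f$}
Apply \eqref{longmark}, and write $N_F(I)=[I\cap F:\Oa^n\cap F]$. The module $\Oa^n\cap F$ has the basis $t^jf/f_F$, $0\le j<m$, which $b_T$ sends to $T^{n-m+j}$ times the vectors \eqref{position}. For $L=g\lambda z_\xi b_TI$ it follows that
\[
\begin{aligned}
 y_F(L)&=Q(m)\tau-\log N_F(I)+\tfrac mn\log N(I)+\gamma_m+O(H^C\vartheta),\\
 \log\covol L&=q(nC_1+D)\tau-\log N(I)+\gamma+O(1/T).
\end{aligned}
\]
Here $\gamma_m$ and $\gamma$ depend only on $g$ and are $O(\log H)$. By \eqref{globalsum}, dropping the error terms costs $\lesssim H^C\vartheta$. The component of $L$ is determined by $g$ and the narrow ideal class of $\bigwedge^nI$. We may therefore replace $\mathbf1_{\cL^\circ}$ by a character $\chi$ of the narrow class group, evaluated at the ideal $(\bigwedge^nI)^{-1}$.

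\stage{Bad primes}
Call a prime bad if it divides the discriminant of $p_1\cdots p_k$. This discriminant has norm at most $T^C$, so $C^{\#\{\text{bad primes}\}}\ll_\epsilon T^\epsilon$. By the second bound in \eqref{localsums}, the $I$ whose bad part has index greater than $T_0^{1/100}$ contribute $\lesssim T_0^{-c}$. The remaining bad parts have total weight $\lesssim1$, and we fix one of them.

\stage{Good primes}
Let $E_i=K[t]/p_i$. At a good prime Hensel's lemma writes $\oo[t]/f$ as a product of rings $\oo_w[z]/z^{e_i}$, where $w$ runs over the places of $E_i$ above it and $z=p_i(t)$. For such a ring, with $e=e_i$, combine \eqref{localmark} with Lemma~\ref{descent} over $E_{i,w}$. The result is an integral over strictly upper triangular $U$ and vectors $\xi$, with Lebesgue measure. The matrix $\Kr(U,\xi)$ is triangular, with $j$th diagonal entry $U_{j,j+1}\cdots U_{e-1,e}\xi_e$, and this entry gives the index in the $j$th layer of the flag $(\ker z^j)$. The valuations of $U_{12},\dots,U_{e-1,e},\xi_e$ are independent geometric variables. When they all vanish, the lattice is the ring itself and has weight one. (For the resulting zeta function compare \cite{Ross}.)

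The good parts thus fall into classes indexed by tuples of ideals $\fa_{ij}\subset\Oa_{E_i}$, $1\le j\le e_i$, prime to the bad primes. A class has total weight $\prod N\fa_{ij}^{-1}$ and character value $\prod\chi(N_{E_i/K}\fa_{ij})^j$. Put
\[
 s_{ij}=\log N\fa_{ij},\qquad x_{ij}=\sum_{j'\ge j}s_{ij'},\qquad x(F)=\sum_i\sum_{j\le m_i}x_{ij},\qquad x_*=x(K^n).
\]
The good part of $\log N_F(I)$ is $x(F)$. With $Y_F=Q(m)\tau-x(F)+\frac mnx_*$, it remains to treat
\begin{equation}\label{model}
 \int\big(1-|x_*-q(nC_1+D)\tau-\beta|\big)_+\prod_{0\ne F\ne K^n}\psi(Y_F-\beta_F)\ \prod_{i,j}d\mu_{ij}(s_{ij}).
\end{equation}
The numbers $\beta,\beta_F$ do not depend on $T$ and have modulus at most $\tau/20$. The measure $\mu_{ij}$ puts mass $\chi(N_{E_i/K}\fa)^j/N\fa$ at $\log N\fa$ for each good $\fa$.

\stage{Smoothing the tails}
For a narrow class character $\chi'$ of a field $E$ of bounded degree, the convexity bound \cite{Rad} states that for $\operatorname{Re}s\ge1/2$,
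\[
 \frac{s-1}{s+1}L(s,\chi')\ll_\epsilon\big(|\operatorname{disc}E|\,(2+|\operatorname{Im}s|)^{[E:\Q]}\big)^{(1-\operatorname{Re}s)_+/2+\epsilon}.
\]
Removing the bad Euler factors costs $O_\epsilon(T^\epsilon)$. Put $\sigma_i=\frac12qd_i^2\log T_0$. We have $|\operatorname{disc}E_i|\ll T_0^{qd_i(d_i-1)}$, so $|\operatorname{disc}E_i|^{1/2}\ll x^{1-1/d_i}$ for $x\ge e^{\sigma_i}$. Perron's formula, truncated at a small power of $x$ and shifted to $\operatorname{Re}s=1/2$, gives
\[
 \sum_{\fa\text{ good},\ N\fa\le x}\chi(N_{E_i/K}\fa)^j=c_{ij}x+O(x^{1-c})\qquad(x\ge e^{\sigma_i}).
\]
By partial summation, $\mu_{ij}((\sigma_i,s])=c_{ij}(s-\sigma_i)+O(T_0^{-c})$ for $s\ge\sigma_i$. The variation of $\mu_{ij}$ on $[0,C\tau]$ is $\lesssim1$, and in particular $|c_{ij}|\lesssim1$. The integrand of \eqref{model} is Lipschitz and is supported where all $s_{ij}=O(\tau)$. Integrating by parts in one variable at a time, we may replace each $\mu_{ij}$ on $(\sigma_i,\infty)$ by $c_{ij}\,ds$. The error is $\lesssim T_0^{-c}$.

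\stage{Simple polytopes}
We show that \eqref{model} is now exactly a polynomial in $\tau$. Write $\psi(y)=\int_0^1\mathbf1_{y\ge\theta}\,d\theta$, and slice according to the value of $x_*$. This expresses the integral as a superposition, with weights independent of $\tau$, of the volumes of polytopes
\[
 x_*=q(nC_1+D)\tau+\beta,\quad Y_F\ge\beta_F,\quad
 s_{ij}\ge\sigma_i\ \ ((i,j)\in\mathcal J),\quad s_{ij}=s_{ij}^0\ \ ((i,j)\notin\mathcal J).
\]
Here $\mathcal J$ is a set of indices, $0\le s_{ij}^0\le\sigma_i$, and the new $\beta,\beta_F$ have modulus at most $\tau/10$. We claim that at every point of such a polytope, the conditions holding with equality are linearly independent. Note that $Y_F\ge-\tau/10$ for every $F$, including $0$ and $K^n$, where $Y_F=0$. Call $F$ tight if $Y_F=\beta_F$.

First, the tight $F$ form a chain. Indeed, for incomparable $F,F'$,
\[
 Y_{F\cap F'}+Y_{F+F'}=Y_F+Y_{F'}-q\tau\dim\frac F{F\cap F'}\dim\frac{F'}{F\cap F'}\le Y_F+Y_{F'}-\tau .
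\]
Second, let $F$ be tight with $0<m_i<e_i$, and obtain $F^\pm$ by replacing $m_i$ with $m_i\pm1$. Then
\[
 s_{i,m_i}=qd_i^2\tau+Y_{F^+}+Y_{F^-}-2Y_F\ge(qd_i^2-\tfrac25)\tau>\sigma_i .
\]
Third, the inequality for $F=\ker p_i$ gives $x_{ij}\le x_{i1}\le d_ix_*/n+O(\tau)$. The $x_{ij}$ sum to $x_*$, so each is $d_ix_*/n+O(\tau)$, with a constant independent of $C_1$. Thus $s_{i,e_i}=x_{i,e_i}>\sigma_i$ if $C_1$ is large.

The chain of tight subspaces divides the indices $(i,j)$ into blocks. By the last two observations, a coordinate $s_{ij}\le\sigma_i$ is a difference $x_{ij}-x_{i,j+1}$ within one block. Adding a constant to the $x_{ij}$ in each block fixes these coordinates, and changes $x_*$ and the tight $x(F)$ arbitrarily. This proves the claim.

The polytopes are bounded, their normals are fixed, and their constant terms are affine in $\tau$. The set of $\tau$ for which a given independent family of conditions defines a vertex is closed, and by the claim it is also open. So the face lattice is constant on the window, and the vertices are affine in $\tau$. A fixed triangulation shows that the volume is a polynomial in $\tau$ of degree at most $\ell-1$.
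\end{proof}

\section{From a random lattice to a fixed lattice}\label{fixedsec}
\subsection{Reduction to a single window}
\begin{lem}[Gluing]\label{glue}
If $\dev{\Phi}\lesssim(|f|/T_0)^\delta$ for every $T_0\ge2|f|$, then there is one polynomial $P$ of degree at most $\ell-1$ with $|\Phi(T)-P(\log T)|\lesssim(|f|/T)^\delta$ for all $T\ge2|f|$.
\end{lem}
\begin{proof}
Let $P_j$ approximate $\Phi$ on the window starting at $T_j=2^{j+1}|f|$, with error $O(\epsilon_j)$, where $\epsilon_j=2^{-\delta j}(\log T_j)^C$. Consecutive windows overlap in an interval of logarithmic length $\log2$, on which $P_{j+1}-P_j=O(\epsilon_j)$. By interpolation this difference is $O((j-i+1)^n\epsilon_j)$ on the $i$th window, for $i\le j$. The sum over $j\ge i$ is $O(\epsilon_i)$. Take $P=\lim P_j$.
\end{proof}

\subsection{The weighted count}
\begin{proof}[Proof of Theorem~\ref{weighted}]
For $n=1$ the sum is $B(0)+O(|f|/T)$. Let $n\ge2$, and assume the theorem in lower degrees. Write $\sum_X$ for the sum over $X\in\End L$ with $\chi_X=f$. By Lemma~\ref{glue} it suffices to prove
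\[
 \dev{T^{-qD}\textstyle\sum_XB(X/T)}\lesssim\vartheta^\delta .
\]
By Section~\ref{uppersec} we may assume that $\vartheta$ is small. Put
\[
 H=\vartheta^{-c_3},\qquad R=\vartheta^{-c_2},\qquad u=\vartheta^{c_1},
\]
where $c_3$, then $c_2/c_3$, then $c_1/c_2$ are chosen sufficiently small. Replace $B$ by
\[
 B_u(Y)=B(Y)\,\psi\big(\Delta(Y)/u-1\big).
\]
By Section~\ref{uppersec} this changes the normalized sum by $\lesssim u^{1/D}$. Every $X$ that now contributes is cyclic, and a suitable Krylov matrix gives
\begin{equation}\label{frame}
 X/T=gC_Tg^{-1},\qquad\|g\|\ll1,\qquad\|g^{-1}\|\ll u^{-1}.
\end{equation}
Put $\psi_F=1-\psi(y_F(L,X)-\log H)$, and expand $\Psi=\prod_F(1-\psi_F)$. This gives
\begin{equation}\label{incexc}
 1=\Psi(L,X)-\sum_{\mathcal F\ne\varnothing}(-1)^{|\mathcal F|}\prod_{F\in\mathcal F}\psi_F,
\end{equation}
where $\mathcal F$ runs over sets of labels of proper nonzero subspaces. We insert each term into the sum separately.

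\stage{Small subspaces form a flag}
Suppose $\psi_F\psi_{F'}\ne0$ and $\dim F\le\dim F'$. The covolumes of $L\cap F$ and $L\cap F'$ are $O(H)$, so $F$ is spanned by vectors of $L$ of length $O(H)$. By \eqref{position} and \eqref{frame}, each of these lies within $O(H\vartheta/u)$ of the real span of $F'$. A vector of $L$ outside $F'$ has distance $\gg1/H$ from that span. Hence $F\subset F'$, and only chains $\mathcal F$ contribute to \eqref{incexc}.

\stage{Counting along a small flag}
A chain corresponds to a factorization $f=f_1\cdots f_r$ with $r\ge2$. Put $n_j=\deg f_j$. A cyclic matrix has exactly one invariant flag with these successive characteristic polynomials. We may therefore sum first over flags of $K$-subspaces of $KL$, and then over all $X$ preserving the flag with these diagonal polynomials. The weight $\prod\psi_F$ depends only on the flag, and it is nonzero for $O(H^C)$ flags.

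Fix such a flag. Its successive quotient lattices are $H^C$-bounded by \eqref{reduction}, and the remaining unipotent factor can be reduced modulo the integral shears. Thus $L=\gamma(L_1\oplus\dots\oplus L_r)$, where the $L_j$ are among the fixed representatives, $\gamma$ carries the standard flag to ours, and $\|\gamma^{\pm1}\|\le H^C$. The upper blocks of $\gamma^{-1}X\gamma$ run freely over fixed lattices. Their sum is a Riemann sum, equal to
\[
 T^{q\sum_{i<j}n_in_j}\big\{B'(X_1/T,\dots,X_r/T)+O(H^C/T)\big\}.
\]
Here $B'$ is independent of $T$, and its Lipschitz norm and support radius are at most $H^C$. The sum vanishes unless all $\|X_j\|\le H^CT$.

Use a Lipschitz partition of unity of mesh $\varepsilon$ in each variable. It writes $B'$, up to $O(\varepsilon H^C)$, as a combination of $(H/\varepsilon)^C$ products of functions of the separate $X_j$. The remainder is controlled by Section~\ref{uppersec}. Since $|f_j|\le|f|$, the induction hypothesis applies to each factor, with $H^CT$ in place of $T$. The product of the resulting polynomials has degree at most $\ell-r$. After summing over flags, the normalized contribution of $\mathcal F$ has seminorm
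\[
 \lesssim H^C(\varepsilon+\varepsilon^{-C}\vartheta^{c}).
\]
Take for $\varepsilon$ a suitable power of $\vartheta$. If $c_3$ is small, the bound is a positive power of $\vartheta$.

\stage{Averaging the ambient lattice}
It remains to treat $\Phi(T)=T^{-qD}\sum_XB_u(X/T)\Psi(L,X)$. Let $\cX$ be the $G$-orbit of $L$ in $\cL_n/K_\infty^\times$. Its preimage $\cL^\circ$ is a union of components of $\cL_n$. Choose $\rho\ge0$ on $\cX$, supported within distance $u^2$ of $L$, with $\mu(\rho)=1$ and $\|\rho\|_{\Lip}\le u^{-C}$. Extend it by zero to the other orbits. The measure $\varphi\,dL$ on $\cL^\circ$ projects to a fixed multiple of $\mu$. Moving the lattice within the support of $\rho$ changes $\Phi$ by $\lesssim u$, so \eqref{unfold} applies to $\Phi$ with this error.

For $Y$ in the support of $B_u$, let $\omega_Y(\xi)$ be the probability density on $\|\xi\|\le1$ proportional to $(\Delta(Y,\xi)-u/2)_+$. Its normalizing integral is $\gg u^{qn+1}$. By \eqref{unfold} and \eqref{krylov} we have, up to an error $\lesssim u$ and a fixed constant factor,
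\begin{equation}\label{averaged}
 \Phi(T)=\int W_T(g)\int(\rho\varphi\Psi)(gM)\,d\nu_T(M)\,dg,
\end{equation}
where $W_T(g)=B_u(Y)\omega_Y(g1)|\det g|$ and $Y=gC_Tg^{-1}$. The function $W_T$ is $O(u^{-C})$. It is supported on the $g$ obeying the bounds in \eqref{frame}, a set of Haar measure $O(u^{-C})$. It differs from $W_{T_0}$ by $O(u^{-C}\vartheta)$. We claim that for each such $g$,
\begin{equation}\label{claim}
 \Big|\int(\rho\varphi\Psi)(gM)\,d\nu_T(M)-\mathcal M_g(T)\Big|\lesssim u^{-C}R^{-c}.
\end{equation}
Given this, \eqref{averaged} and Proposition~\ref{mass} yield
\[
 \dev{\Phi}\lesssim u+u^{-C}(R^{-c}+H^C\vartheta+T_0^{-c}),
\]
which is at most a positive power of $\vartheta$.

\stage{Equidistribution}
For $w=\sum_jw_jJ^j\in\fu(1)$ put $\zeta_w=\exp\sum_jw_j(RC_T)^j$. It centralizes $C_T$, so it preserves $\nu_T$. It preserves the span of each $F$, and its eigenvalues are $1+O(R\vartheta)$. Hence $(\varphi\Psi)(g\zeta_wM)=(\varphi\Psi)(gM)+O(R\vartheta)$. Moreover
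\[
 a_R^{-1}\zeta_wa_R=\exp\sum_jw_jC_{T/R}^j=e^w+O(R\vartheta),\qquad
 \zeta_w=(1+O(R^n\vartheta))\,a_Re^wa_R^{-1}.
\]
Replace $M$ by $\zeta_wM$ in the integral in \eqref{claim} and average over $w$. Up to an error $\lesssim u^{-C}R^n\vartheta$, the integral becomes
\[
 \int(\varphi\Psi)(gM)\ \cP_R(\rho\circ g)(a_R^{-1}M)\,d\nu_T(M).
\]
The map $a_R^{-1}$ carries $\nu_T$ to $\nu_{T/R}$. On the support of the integrand, $a_R^{-1}M$ is moderate and
\[
 y_F(a_R^{-1}M)\ge\log H-O(\log(R/u))\ge0\qquad(0\ne F\ne K^n).
\]
By Proposition~\ref{nondiv} at height $T/R$, the point $a_R^{-1}M$ meets the hypothesis of Theorem~\ref{equi} outside a set of measure $\lesssim R^{-c}$. Translation by $g$ permutes the $G$-orbits together with their invariant probabilities. Outside the exceptional set we therefore have
\[
 \cP_R(\rho\circ g)(a_R^{-1}M)=\mathbf1_{\cL^\circ}(gM)+O(u^{-C}R^{-c}).
\]
This proves \eqref{claim}, and with it the theorem.
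\end{proof}

\subsection{The sharp cutoff}
\begin{proof}[Proof of Theorem~\ref{main}]
Fix a window. By Theorem~\ref{upper} we may assume that $\vartheta$ is small. With $\delta$ from Theorem~\ref{weighted}, put $\varepsilon=\vartheta^{\delta/2}$ and $B(Y)=1-\psi((\|Y\|_0-1)/\varepsilon)$. Then
\[
 \sum_XB\big((1+\varepsilon)X/T\big)\le N_f(T)\le\sum_XB(X/T).
\]
After a fixed rescaling, Theorem~\ref{weighted} evaluates both sides with one polynomial $P$ and an error $\lesssim T^{qD}\varepsilon^{-1}\vartheta^\delta$. Theorem~\ref{upper} shows that $|P|\lesssim1$ on the window. Since the degree is bounded, the same holds for $P$ and $P'$ on a slightly larger interval. The two sides thus differ by $\lesssim\varepsilon T^{qD}$, and $\dev{T^{-qD}N_f(T)}\lesssim\vartheta^{\delta/2}$.

Lemma~\ref{glue} gives the expansion, with $\delta/2$ in place of $\delta$. Finally, \eqref{LSZ} and the equivalence of norms show that $P_f$ has degree exactly $\ell-1$.
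\end{proof}

\end{document}
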